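\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A $T/\log^2T$ law for the slowdown of a RW driven by an asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk (RW) with monotone local jump rates on top of the stationary totally asymmetric exclusion process (TASEP), with no separation of time scales and no small parameter. For all but countably many densities we prove a law of large numbers, and we show that any deviation of the speed up to time $T$ has probability at most $\exp(-cT/\log^2T)$. This order is attained, for every speed between the characteristic speed and the typical one, when these two speeds cross at a suitable other density. When they do not meet, all deviations are exponentially unlikely, even if the walk has traps. The optimal order is produced by $\log T$ nested weak antishocks.
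\end{abstract}

\section{Introduction}

\subsection{Background}
A random walk in a rapidly mixing dynamic environment is exponentially unlikely to move at a wrong speed. Avena, den Hollander and Redig \cite{AHR} found that a conservation law can destroy this property: on the symmetric exclusion process, a walk can be held near the origin at subexponential cost. This is called \emph{slowdown}. Avena, Jara and V\"ollering \cite{AJV} obtained an explicit large deviation principle on the same environment by making the walk infinitely slower than the particles. Without that simplification, the law of large numbers and the strict monotonicity of the speed were proved in \cite{HKT} and \cite{CKR}.

Much less is known when the exclusion process is asymmetric, hence non-reversible and with a nonlinear hydrodynamic equation. A law of large numbers is proved in \cite{ABHS} under a ballisticity assumption, and the general case is raised as an open problem in \cite{CP}. We are not aware of any result on slowdown. In this article we ask whether it occurs for TASEP, and at what cost.

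\subsection{The model and result at a glance: an example}
Let particles of density $\rho$ jump to the right at rate one, subject to exclusion. Small perturbations of the density travel at the \emph{characteristic speed} $u=1-2\rho$. On an empty site the walk jumps right at rate $\alpha>0$ and left at rate $\beta>0$. On an occupied site the rates are exchanged. We show that $X_T/T$ converges to a constant $v$, except possibly at countably many densities, which we exclude.

If $\alpha<\beta$ there is no slowdown: every deviation from $v$ is exponentially unlikely. If $\alpha>\beta+1$ and $\rho$ is small, then $v>u$ and
\[
-\log\PP(X_T\approx wT)\asymp\frac{T}{\log^2T}\qquad\text{for every }w\in[u,v),
\]
while speeds outside $[u,v]$ remain exponentially unlikely.

Here is the origin of this scale. To trap the walk, the density near it must be changed by an amount of order one at all times. A change of size $\delta$ can be maintained by an antishock, at a cost of order $\delta^3$ per unit time. Inside the modified region one can place smaller antishocks, which change the density by a further $\delta$, and so on. There is room for $n\asymp\log T$ generations. With $\delta\asymp1/n$ the total cost is $n\delta^3T\asymp T/\log^2T$.

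\subsection{Discussion}
The cost $\delta^3$ comes from the Jensen--Varadhan theory \cite{Var}, completed for TASEP by Quastel and Tsai \cite{QT}. That theory concerns a single macroscopic scale. Our deviations have zero cost on that scale, and the work consists in adding costs over a diverging number of scales.

The description of a deviation by a network of abnormally short paths, and its link with entropy production, are due to Das, Dauvergne and Vir\'ag \cite{DDV} for the directed landscape; see also \cite{DT}. We use this picture, although not their theorems. Our construction of the speed follows the sprinkling scheme of \cite{CKR,CP}. The new ingredients are a covering argument that gives the factor $\log^2T$, the cascade that attains it, and an entropy balance along arbitrary Lipschitz curves that holds with exponentially small error.

Some questions remain. We obtain the order of the cost but not a limiting constant. We do not show that the exceptional set of densities is empty. Theorem \ref{main} does not decide the borderline case in which the two speeds touch without crossing. The proofs use total asymmetry.

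\subsection{Organization of the article}
Sections \ref{s2} and \ref{s3} contain the model and the results. Section \ref{s4} recalls the first-passage description of TASEP. Section \ref{s5} constructs the speed. Section \ref{s6} proves the upper bound at speed $T/\log^2T$, Section \ref{s7} the exponential bounds, and Section \ref{s8} the lower bound. Section \ref{s9} treats the example.

\section{The model}\label{s2}

\subsection{The environment}
Each $x\in\Z$ carries a Poisson clock of rate one. When it rings, a particle at $x$ moves to $x+1$ if that site is empty. For $u\in[-1,1]$, let $(\eta_t)_{t\in\mathbb R}$ under $\PP_u$ be the stationary process with Bernoulli marginals of density $(1-u)/2$.

The \emph{height function} is defined by $h(0,0)=0$ and $h(t,x)-h(t,x-1)=1-2\eta_t(x)$, with $h(\cdot,x)$ increasing by $2$ at each jump from $x$. We interpolate linearly in $x$. The mean slope is $u$. There are two standard symmetries. The function $h(t,-x)$ has law $\PP_{-u}$ (\emph{particle--hole symmetry}), and $-h(-t,-x)$ has law $\PP_u$ (\emph{time reversal}).

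\subsection{The random walk}
Let $c^\pm\ge0$ be local functions on $\{0,1\}^\Z$. Given the environment, the walk $X$ starts at $0$ and jumps from $x$ to $x\pm1$ at rate $c^\pm(\eta_t(x+\cdot))$. We also write $\PP_u$ for the joint law. We assume that the rates are either of \emph{type L}, meaning that $c^+$ is nonincreasing and $c^-$ is nondecreasing in $\eta$, or of \emph{type R}, meaning the opposite.

We construct $X$ by thinning a Poisson clock of integer rate $\Lambda\ge1$, and use three standard facts. Throughout, $c$ and $C$ denote positive constants that may depend on all fixed parameters.
\begin{itemize}
\item \emph{Monotonicity.} For type L, if $\eta\le\eta'$ in the region visited and $X_0\ge X'_0$, the walks can be coupled so that $X\ge X'$.
\item \emph{Finite speed.} There is $K$ such that, outside an event of probability $Ce^{-N}$, the walk up to time $N$ depends on the environment only through the initial data and the rings in $[-KN,KN]$.
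\item Let $P_j$ count the rings of the clock of the walk in the \emph{block} $[jN,(j+1)N]$. By Chebyshev's inequality, for $N\ge N_0(\eps)$ and $T\ge N$,
\begin{equation}\label{clock}
\PP\Big(\sum_{0\le j\le T/N}(P_j-2\Lambda N)^+>\eps T\Big)\le e^{-\eps T/4}.
\end{equation}
\end{itemize}

\section{Main results: large deviations}\label{s3}
Put $m_T(a)=\EE_aX_T/T$ and $v(a)=\limsup_{T\to\infty}m_T(a)$. Arguments outside $[-1,1]$ are replaced by the nearest endpoint. By monotonicity, $v$ is nondecreasing for type L and nonincreasing for type R. It is therefore continuous outside a countable set. Let $V(a)$ be the closed interval with endpoints $v(a-)$ and $v(a+)$. We call $a\in[-1,1]$ a \emph{resonance} if $a\in V(a)$.

\begin{theorem}\label{lln}
Let $u\in(-1,1)$ be a continuity point of $v$. Then $X_T/T\to v(u)$, $\PP_u$-a.s. For every $\eps>0$ there is $c>0$ such that, for large $T$,
\[
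\PP_u(|X_T/T-v(u)|>\eps)\le e^{-cT/\log^2T}.
\]
\end{theorem}

By particle--hole symmetry we may assume that $v(u)\ge u$. Our main result is the following.

\begin{theorem}\label{main}
Let $u\in(-1,1)$ be a continuity point of $v$ with $v(u)\ge u$. The following bounds hold for large $T$.
\begin{itemize}
\item[(i)] If $F$ is closed and disjoint from $[u,v(u)]$, then $\PP_u(X_T/T\in F)\le e^{-cT}$.
\item[(ii)] If there is no resonance in $[-1,u)$, the same is true for every closed $F$ not containing $v(u)$. This is always the case for type R.
\item[(iii)] Suppose that $v(b)<b$ for some $b\in(-1,u)$. Then, for $w\in[u,v(u))$ and $0<\eps<v(u)-w$,
\[
e^{-CT/\log^2T}\le\PP_u(|X_T/T-w|<\eps)\le e^{-cT/\log^2T}.
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{ex}
Let the rates be strictly positive and of type L. Suppose that the drift $c^+-c^-$ is less than $-1$ on the full configuration and greater than $1$ on the empty one. Then $v(u)>u$ and case (iii) holds at every continuity point $u<1$ close enough to $1$.
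\end{corollary}

Behind (iii) lies a statement about TASEP alone. Fix $R\ge1$ and put $\ell=\lceil\log T\rceil^{10}$. Let $\mathcal A_T(\eps)$ be the event that for at least $\eps T/\ell$ times $t\in\ell\Z\cap(0,T]$ there is an integer $|x|\le RT$ with
\[
|h(t,x+\ell)-h(t,x)-u\ell|>\eps\ell.
\]

\begin{theorem}\label{env}
For $u\in(-1,1)$, $0<\eps<1-|u|$ and large $T$,
\[
e^{-CT/\log^2T}\le\PP_u(\mathcal A_T(\eps))\le e^{-cT/\log^2T}.
\]
\end{theorem}

\section{Geodesics and their cost}\label{s4}

\subsection{The variational formula}
A \emph{path} moves forward in time and makes finitely many nearest-neighbour steps, possibly several at once, but none at a ring time. Its \emph{length} $|\gamma|$ is its number of steps plus twice the number of rings that it meets. Let $d(p,q)$ be the least length of a path between the space-time points $p$ and $q$. For $q$ later than $t$,
\begin{equation}\label{var}
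h(q)=\min_y\{h(t,y)+d((t,y),q)\}.
\end{equation}
This is Sepp\"al\"ainen's envelope formula \cite{Sep}: at a ring at $x$, both sides are updated by $h(x)\mapsto\min\{h(x)+2,h(x\pm1)+1\}$. A minimizing path is a \emph{geodesic}. Along it, $h$ increases by exactly the length. The function $d$ is $1$-Lipschitz in each position and increases with the time interval. We use this to round points, at the price of bounded errors.

For $|a|\le1$ and $t>0$ define
\[
L_a(t,x)=ax+\frac{1-a^2}2t,\qquad
g(t,x)=\max_{|a|\le1}L_a(t,x)=\begin{cases}(t^2+x^2)/2t,&|x|\le t,\\|x|,&|x|\ge t.\end{cases}
\]
Write $g(t,bt)-L_a(t,bt)=tB(b,a)$. The function $B(\cdot,a)$ is convex and equals $(b-a)^2/2$ for $|b|\le1$. We say that $d\le g+r$ on a set if $d(p,q)\le g(q-p)+r$ for all time-ordered pairs in it, and similarly for other inequalities. Outside the cone $|x|<t$ we always have $d\ge g$. Since $h$ is $1$-Lipschitz in $x$, the minimum in \eqref{var} with $g$ in place of $d$ can be restricted to the closed cone.

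A path $\gamma$ with displacement $(\tau,b\tau)$ has \emph{direction} $b$, \emph{excess} $e=(g(\tau,b\tau)-|\gamma|)/\tau$, and \emph{cost}
\begin{equation}\label{W}
W(\gamma)=\int_{-1}^1\big(L_a(\tau,b\tau)-|\gamma|\big)^+da=\tfrac{4\sqrt2}3\,\tau(e^+)^{3/2}\le\tau .
\end{equation}
Indeed, $e>0$ forces $|b|<1$ and $|\gamma|<\tau$, and the integrand vanishes at $a=\pm1$.

\subsection{Tail estimates}
\begin{lemma}\label{tails}
(a) $\PP(d(0,(\tau,x))\le k)\le\exp\big(4-\int_{-1}^1(L_a(\tau,x)-k)^+da\big)$.

(b) Let $1\le r\le D$. On a square of side $D$, the inequality $d\ge g-r$ fails with probability at most $CD^4e^{-cr^{3/2}D^{-1/2}}$, and $d\le g+r$ fails with probability at most $CD^4e^{-cr^4D^{-2}}$. These events depend only on the rings in the time span of the square and within distance $2D$ of it.

(c) For $a<1$ there is $c_1>0$ such that $\PP(d(0,(\tau,x))\le g(\tau,x)-\tau^{1/3})\ge c_1$ for large $\tau$ and $|x|\le a\tau$.
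\end{lemma}
\begin{proof}
The function $d(0,\cdot)$ is the height started from $|x|$. Hence, for $m,n\ge1$ and $x=m-n$, we have $d(0,(\tau,x))\ge m+n$ exactly when $G(m,n)\le\tau$, where $G$ is the last-passage time with exponential weights. Put $t_0=(\sqrt m+\sqrt n)^2$, so that $g(t_0,x)=m+n$. We use three known facts.
\begin{itemize}
\item For $0<z<z'<1$, $\log\EE e^{(z'-z)G}\le\int_z^{z'}(\frac m\zeta+\frac n{1-\zeta})d\zeta$. This follows from Rains' identity \cite[Proposition 2.1]{EJS}.
\item $\PP(G\le(1-\kappa)t_0)\le Ce^{-cmn\kappa^3}$ for $0<\kappa\le1$, by \cite[Proposition 1.4]{Joh} and \cite[Theorem 2]{LR}.
\item If $m,n\to\infty$ and $m/n$ converges in $(0,\infty)$, then $(G-t_0)/t_0^{1/3}$ converges in law to a positive multiple of a Tracy--Widom variable \cite{Joh,RRV}.
\end{itemize}
The first fact, with $a=2\zeta-1$, gives
\[
\PP(G>\tau)\le\exp\Big(-\int_{-1}^1\frac{(L_a(\tau,x)-m-n)^+}{1-a^2}da\Big).
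\]
This proves (a). With \eqref{W} and a union bound it also proves the first half of (b).

For the second half, let $m+n$ be the least integer above $g(\tau,x)+r$ with the parity of $x$. Then $t_0-\tau\ge2r$, because $\partial_tg\le1/2$. Also $\min(m,n)\ge r/2$, $\max(m,n)\ge t_0/4$ and $t_0\le CD$. Apply the second fact with $\kappa=2r/t_0$. Locality holds because each step has length one. Finally, (c) follows from the third fact by passing to subsequences.
\end{proof}

From (b), \eqref{var} and Hoeffding's inequality at time $-RT$ we get, for all $R,\eps>0$ and large $T$,
\begin{equation}\label{macro}
\PP_u\Big(\sup_{[-RT,RT]^2}|h-L_u|>\eps T\Big)\le e^{-cT}.
\end{equation}

\subsection{Forests}
Fix an integer $s\ge1$. A \emph{piece} is a path from time $js$ to time $(j+1)s$, for some $j$. A family of pieces is \emph{disjoint} if no two pieces with the same $j$ meet. For a square $Q$ of side $D\ge s$, let $Z(Q,s)$ be the largest total cost of a disjoint family of pieces that start in $Q$ and each cost at least $20\log D$. It depends only on the rings within distance $2s$ of $Q$.

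\begin{lemma}\label{forest}
(a) For large $D$, $\EE e^{Z(Q,s)/2}\le2$.

(b) Let $t_0\in s\Z$, and take $M$ later points of $s\Z\times\Z$, called leaves. One can choose geodesics from time $t_0$ to the leaves whose pieces form a disjoint family after at most $M$ of them are removed.
\end{lemma}
\begin{proof}
(a) A piece of positive cost has at most $CD^4$ possible triples $(p,q,k)$ of endpoints and length, and the triple determines $W$. A disjoint family witnesses the disjoint occurrence of the decreasing events $\{d(p,q)\le k\}$. Apply the BK inequality \cite{BK} to a fine time discretization and pass to the limit. Summing over sets of triples and using Lemma \ref{tails}(a), we find
\[
\EE e^{Z/2}\le\prod_{(p,q,k)}(1+e^{4-W/2})\le\exp(CD^4D^{-10}).
\]

(b) Work backward, one interval of length $s$ at a time. Choose successively a geodesic piece ending at each current point. If it meets a piece already chosen, replace its part before the last meeting by the corresponding part of that piece. Then pieces with different starting points do not meet. Keep one piece for each starting point. Each removed piece corresponds to a merger, and there are at most $M$ mergers.
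\end{proof}

\section{The block estimate}\label{s5}
We write this section for type L. For type R replace $X$ by $-X$. A configuration is \emph{$(a,r)$-flat} on an interval if $h(x)-ax$ has oscillation at most $r$ there. Let $X^a$ denote a walk with law $\PP_a$.

\begin{lemma}\label{comp}
There is $C_0$ with the following property. Let $\kappa\in(0,1)$, $\kappa^2r\ge1$ and $\tau=\lceil C_0r/\kappa^2\rceil\le N$. Let $\eta_0$ be $(a,r)$-flat on $[-KN,KN]$. Then each of the inequalities
\[
X_N\ge X^{a-\kappa}_N-C\tau,\qquad X_N\le X_N^{a+\kappa}+C\tau
\]
holds, in a suitable coupling, with probability at least $1-N^Ce^{-c\kappa^2r}$.
\end{lemma}
\begin{proof}
We prove the first one; the second is symmetric. It is immediate if $a-\kappa\le-1$. By finite speed we may assume that $\eta_0$ is $(a,r+4)$-flat on $\Z$. Let $h'$ be stationary with slope $a-\kappa$ and driven by the same clocks. Put $b=a-\kappa/2$ and $b'=a-3\kappa/4$. With the required probability, $|d-g|\le r$ on $[0,\tau]\times[-CN,CN]$, and
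\[
h'(0,z)-h'(0,y)\le b'(z-y)+r\quad\text{for }y\le z,\ |z|\le CN.
\]

Consider \eqref{var} between times $0$ and $\tau$. For $h$, a direction at most $b$ is worse than the direction $a$ by at least $\tau B(b,a)-Cr$. For $h'$, a direction at least $b$ is worse than $b'$ by at least $\tau B(b,b')-Cr$. Both quantities are positive if $C_0$ is large.

Thus an $h$-geodesic to $(\tau,x+1)$ starts weakly to the left of an $h'$-geodesic to $(\tau,x)$. The two paths meet, and exchanging their final parts gives
\[
h(\tau,x)+h'(\tau,x+1)\le h(\tau,x+1)+h'(\tau,x).
\]
So $\eta_\tau\le\eta'_\tau$ on $[-C'N,C'N]$, where $C'$ is as large as we wish. Start the second walk at $-4\Lambda\tau$. With probability $1-2e^{-c\tau}$ it is not to the right of $X$ at time $\tau$. Monotonicity and finite speed preserve this order until time $N$.
\end{proof}

Let $V_\eps(a)$ be the $\eps$-neighbourhood of the interval with endpoints $v(a\pm\eps)$.

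\begin{lemma}[Block estimate]\label{block}
Let $\nu=0.05$. For every $\eps>0$ there is $\theta>0$ such that, for large $N$, every $a\in[-1,1]$ and every $\eta_0$ that is $(a,\theta N)$-flat on $[-KN,KN]$,
\[
\PP(X_N/N\notin V_\eps(a)\mid\eta_0)\le e^{-N^\nu}.
\]
\end{lemma}
\begin{proof}
Put $r=N^{0.6}$ and $\kappa=N^{-0.1}$. Under $\PP_a$, outside probability $e^{-cN^{0.2}}$, the configuration is $(a,r)$-flat on every interval of length $2KN$ in $[-N^5,N^5]$, at every time $jN\le N^4$. On such configurations, Lemma \ref{comp} bounds the conditional mean of each block increment, with error $O(N^{0.8})$. Truncate the increments at $2\Lambda N$ and apply Azuma's inequality. For $t\in[N^2,N^4]$ we obtain
\begin{equation}\label{az}
\PP_a\big(m_N(a-\kappa)-\kappa\le X_t/t\le m_N(a+\kappa)+\kappa\big)\ge1-e^{-N^{0.19}}.
\end{equation}
Take expectations and iterate along $N,N^2,N^4,\dots$ This gives
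\begin{equation}\label{iter}
m_N(a-2\kappa)-4\kappa\le m_t(a)\le m_N(a+2\kappa)+4\kappa\qquad(t\ge N^2).
\end{equation}
In particular $v(a)\le\liminf_Nm_N(a')$ for $a<a'$. Now \eqref{az} with $N=\lfloor\sqrt t\rfloor$ shows that, for fixed $a,\eps$ and large $t$,
\begin{equation}\label{stat}
\PP_a(X_t/t\notin V_\eps(a))\le e^{-t^{0.09}}.
\end{equation}

To conclude, apply Lemma \ref{comp} with $r=\theta N$ and $\kappa=\eps/4$. Use monotonicity to replace $a\pm\kappa$ by points of a finite grid of mesh $\eps/4$, and apply \eqref{stat} there with $\eps/4$.
\end{proof}

\section{The upper bound}\label{s6}

\subsection{The upper bound for the environment}
\begin{proof}[Proof of the upper bound in Theorem \ref{env}]
By particle--hole symmetry it suffices to treat the event that there are at least $\eps T/4\ell$ times $t\in\ell\Z\cap[\eps T/8,T]$, each with a site $|x|\le RT$ such that
\begin{equation}\label{defect}
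h(t,x+\ell)-h(t,x)<(u-\eps)\ell.
\end{equation}
For a small $c_0>0$, set
\[
I=[u-\tfrac\eps2,u-\tfrac\eps4],\quad s=\lceil\log T\rceil^7,\quad\delta=\frac{c_0}{\log T},\quad\vartheta=\frac{\delta^2}8,\quad f_a=h-L_a.
\]

\emph{Step 1: two unlikely events.} For $a\in I$, the function $f_a(0,\cdot)$ is a random walk with drift at least $\eps/4$. Outside probability $CTe^{-c\vartheta T}$ we therefore have
\begin{equation}\label{init}
f_a(0,y)\le f_a(0,y')+\vartheta\eps T/8\quad\text{for }a\in I,\ y\le y',\ |y|\le(R+2)T.
\end{equation}

Call $t$ \emph{spoiled} if $d\le g+\vartheta r$ fails on $[t-r,t]\times[-(R+2)T,(R+2)T]$ for some integer $r\in[\ell,t]$. For given $(t,r)$ this has probability at most $T^Ce^{-c\vartheta^4r^2}\le e^{-2r}$. If $\eps T/8\ell$ multiples of $\ell$ are spoiled, their intervals $(t-r,t)$ contain a disjoint subfamily of total length at least $\eps T/16$. By independence, this has probability at most
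\[
e^{-\eps T/16}\prod_{t,r}(1+e^{-r})\le2e^{-\eps T/16}.
\]

We may thus assume \eqref{init}, and that \eqref{defect} holds at $M\ge\eps T/8\ell$ unspoiled times. Take the corresponding points $(t,x+\ell)$ as leaves in Lemma \ref{forest}, with $t_0=0$.

\emph{Step 2: bending requires excess.} Fix a leaf and $a\in I$. Follow the geodesic backward until it reaches or passes the line of velocity $a$ through $(t,x)$, or else until time $0$. Let $z$ be the point reached and $r$ the elapsed time. By \eqref{defect}, $f_a(t,x+\ell)\le f_a(t,x)-\eps\ell/2$. Since $t$ is not spoiled, $f_a(t,x)$ exceeds the value of $f_a$ on the line at time $t-r$ by at most $\vartheta\max(r,\ell)+C$. Using \eqref{init} if the line was not reached, we get
\[
f_a(t,x+\ell)-f_a(z)\le2\vartheta r-\eps\ell/3.
\]

On the other hand, along a geodesic of duration $r$ with $k$ steps, $f_a$ increases by at least $(1-|a|)k-r/2$. Hence $r\ge\eps\ell/2$, and this part of the geodesic stays in a deterministic square $Q$ of side $CT$. Let $b_i,e_i$, for $1\le i\le n=\lfloor r/s\rfloor$, be the directions and excesses of its complete pieces, counted from the leaf. On the incomplete piece $f_a$ decreases by at most $s/2$. Therefore
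\begin{equation}\label{bend}
\frac1n\sum_{i\le n}\big(B(b_i,a)-e_i\big)\le\frac{\delta^2}4.
\end{equation}

\emph{Step 3: there is bending at half of the levels.} Call $a$ \emph{exceptional} for the leaf if $n^{-1}\sum_{i\le n}B(b_i,a)\le\delta^2$. Let $b^{(k)}$ be the mean direction of the last $2^k$ pieces of its geodesic. These numbers do not depend on $a$. If $a$ is exceptional and $2^k\le n<2^{k+1}$, convexity gives $B(b^{(k)},a)\le2\delta^2$, so $|a-b^{(k)}|\le2\delta$. The exceptional levels thus have measure at most $4\delta(1+\log_2T)$. This is at most $|I|/2$ if $c_0$ is small.

For a piece $\gamma$ with direction $b$ and excess $e$, put
\[
\phi_\gamma(a)=\big(e-\tfrac12B(b,a)\big)^+\mathbf 1\{e\ge\delta^2/8\}.
\]
By \eqref{W}, $s\int\phi_\gamma\le\sqrt2\,W(\gamma)$. Moreover $\phi_\gamma\equiv0$ unless $W(\gamma)\ge cs\delta^3\gg\log T$. If $a$ is not exceptional, \eqref{bend} shows that the average of $\phi_\gamma(a)$ over the $n$ pieces is at least $\delta^2/8$.

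\emph{Step 4: covering.} Let $M(a)$ count the leaves for which $a$ is not exceptional. Their intervals $(t-ns,t)$ have length at least $\eps\ell/3$ and distinct right endpoints in $\ell\Z$. So they contain a disjoint subfamily of total length at least $\eps\ell M(a)/6$. Summing over the distinct pieces of the forest that start in $Q$, we obtain
\[
\sum_\gamma s\,\phi_\gamma(a)\ge c\,\delta^2\ell M(a).
\]
Integrate over $I$. By Step 3 and Lemma \ref{forest}(b), $Z(Q,s)+Ms\ge c\,\delta^2T$. Since $Ms\le T/\log^3T$, Lemma \ref{forest}(a) bounds the probability of this event by $2e^{-cT/\log^2T}$.
\end{proof}

\subsection{The upper bound for the walk}
\begin{proof}[Proof of Theorem \ref{lln}]
Let $u\in(-1,1)$ be arbitrary for now. Given $\eps$, take $\theta$ from Lemma \ref{block}, and put $N=\lceil8/\theta\rceil\ell$ and $R=4\Lambda$. If $\eps'$ is small, then outside $\mathcal A_T(\eps')$ all but $\eps T/N$ blocks start from a configuration that is $(u,\theta N)$-flat on each interval of length $2KN$ in $[-RT,RT]$. By the Markov property, the probability that the walk stays in $[-3\Lambda T,3\Lambda T]$ and $\eps T/N$ of these blocks have speed outside $V_\eps(u)$ is at most $2^{T/N}e^{-\eps TN^{\nu-1}}$. With \eqref{clock} this gives
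\begin{equation}\label{two}
\PP_u(X_T/T\notin V_{C\eps}(u))\le e^{-cT/\log^2T}+e^{-cT/(\log T)^{10(1-\nu)}}.
\end{equation}

In particular, \eqref{stat} holds with exponent $0.95$ in place of $0.09$; for $a=\pm1$ this is trivial. The last paragraph of the proof of Lemma \ref{block} then gives that lemma with $\nu=0.9$. Using \eqref{two} again with this value proves the bound. Almost sure convergence follows from the Borel--Cantelli lemma.
\end{proof}

\section{The entropy estimate}\label{s7}
Fix $u\in(-1,1)$ and a convex $S\in C^2([-1,1])$ with $S(u)=0$. Its entropy flux for Burgers' equation is $J(a)=\int_u^abS'(b)\,db$.

Let $N$ be a power of two, $T$ a multiple of $N$, and $A=4\Lambda$. A \emph{skeleton} is a function $Y$ on $[0,T]$, with $Y(0)=0$, that takes integer values at multiples of $N$ and has constant slope $w_j\in[-A,A]$ on block $j$. Let $u_j$ be the mean slope of $h(jN,\cdot)$ on $[Y(jN),Y(jN)+N]$. Block $j$ is \emph{$\theta$-flat} if $h-L_{u_j}$ has oscillation at most $\theta N$ on the square of side $2N/\theta$ centred at $(jN,Y(jN))$.

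\begin{proposition}[Entropy balance]\label{bal}
Let $\eps>0$. Take $\theta$ small enough, then $N$ large enough. For large $T$, with probability at least $1-e^{-cT}$, every skeleton has at most $\theta T/N$ blocks that are not $\theta$-flat, and satisfies
\[
\Big|\frac NT\sum_j\big(w_jS(u_j)-J(u_j)\big)\Big|\le\eps.
\]
\end{proposition}

\subsection{Flat squares}
A square of side $r$ and centre $p$ is \emph{$\delta$-flat from above} if there is $|a|\le1$ such that $h(p')-h(p)\le L_a(p'-p)+\delta r$ at all its points $p'$. Flatness from below is defined symmetrically, and time reversal exchanges the two notions. If both hold, the two linear functions differ by at most $2\delta r$ on the square. Then $h-L_a$ has oscillation at most $4\delta r$.

\begin{lemma}\label{flat}
Let $r$ be large and $r^{-0.01}\le\delta\le1$. The square is $\delta$-flat from above outside an event of probability $e^{-c\delta^2r}$ that depends only on the rings within distance $Cr/\delta$.
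\end{lemma}
\begin{proof}
Put $r'=C_2r/\delta$ with $C_2$ large. By Lemma \ref{tails} we may assume that $|d-g|\le\delta r/4$ on the concentric square of side $4r'$. By \eqref{var} there is a point $q$, at time $r'$ before $p$ and within spatial distance $r'$, such that
\[
h(p')-h(p)\le g(p'-q)-g(p-q)+\delta r/2+C.
\]
The differential of $g$ at $p-q$ is some $L_a$, and $\nabla g$ is $C/r'$-Lipschitz for $t\ge r'/2$. Taylor's formula concludes the proof.
\end{proof}

\subsection{A local entropy inequality}
For a square $Q$ of side $D$, let $kQ$ be the concentric square of side $kD$. Put $s=\lfloor D^{0.9}\rfloor$ and $Z_Q=Z(30Q,s)$.

\begin{lemma}\label{loc}
Let $D$ be large and suppose that $d\le g+D^{0.9}$ on $30Q$. There is a function $\bar h$ on $3Q$, with $u_Q=\partial_x\bar h\in[-1,1]$, such that $|\bar h-h|\le CD^{0.99}$ and the following hold.

(a) For every Lipschitz $\zeta$ with values in $[0,1]$ and support in $2Q$,
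\[
\iint S(u_Q)\partial_t\zeta+J(u_Q)\partial_x\zeta\ge-CZ_Q-C(1+D\operatorname{Lip}\zeta)D^{0.92}.
\]

(b) If $\bar h-L_a$ has oscillation at most $\delta r$ on a square of side $r$ in $3Q$, the mean of $|u_Q-a|$ on that square is at most $2\sqrt\delta$.
\end{lemma}
\begin{proof}
Let $t_0$ be the last multiple of $s$ before $4Q$. Apply Lemma \ref{forest} to a grid of $M\le CD^{0.02}$ leaves in $4Q$, of mesh $O(D^{0.99})$. Retain only the geodesics of positive excess. They have length less than $5D$, so they stay in $30Q$.

For a retained piece $\gamma$ from $p=(js,y)$ to $q=((j+1)s,y')$, put $\Pi_\gamma(x)=h(p)+g(s,x-y)$. Let $\Theta_\gamma$ be the largest convex function below $\Pi_\gamma$ with $\Theta_\gamma(y')\le h(q)$. Since $|\gamma|\ge|y'-y|$, we have $\Theta_\gamma(x)\ge h(p)+|x-y|$. Thus $\Theta_\gamma$ is $1$-Lipschitz, satisfies $\Theta_\gamma\ge\Pi_\gamma-s/2$, and equals $\Pi_\gamma$ outside $(y-s,y+s)$.

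Start from $\bar h=h$ at time $t_0$. Between multiples of $s$, let $\bar h$ evolve by the Hopf--Lax formula, which is \eqref{var} with $g$ in place of $d$ and with real $y$. At time $(j+1)s$, replace $\bar h$ successively by its minimum with each $\Theta_\gamma$ ending at that time.

By induction, $\bar h\le h$ at the endpoints of retained pieces, and $\bar h\le\Pi_\gamma$ just before $\Theta_\gamma$ is used. Also $\bar h\le h$ at the other leaves, since their geodesics have no positive excess. Each point of $3Q$ has an earlier leaf within distance $CD^{0.99}$, and $h$ is nondecreasing in time. Hence $\bar h\le h+CD^{0.99}$ on $3Q$. Conversely,
\[
\bar h(q)\ge\min_p\{h(p)+g(q-p)\}-s/2\ge h(q)-CD^{0.9},
\]
where $p$ ranges over points at time $t_0$ and starting points of earlier retained pieces.

(a) Between multiples of $s$, the function $u_Q$ is an entropy solution of Burgers' equation. So we only have to bound the increases of $\int\zeta S(u_Q)\,dx$ at the replacements. For a given $\gamma$ write $E(\varphi)=\int_{y-s}^{y+s}S(\varphi')$. If $\psi\le\Pi$, with equality at $y\pm s$, then convexity and integration by parts give
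\[
E(\psi)-E(\Pi)\ge\int S'(\Pi')(\psi-\Pi)'=\int S''(\Pi')\Pi''(\Pi-\psi)\ge0.
\]
Take $\psi=\bar h\vee\Theta$. Then
\[
E(\bar h\wedge\Theta)-E(\bar h)=E(\Theta)-E(\bar h\vee\Theta)\le E(\Theta)-E(\Pi).
\]
For convex $\varphi$, the integral $\int(\varphi'-a)^+dx$ is the value of $\varphi-ax$ at the right endpoint minus its minimum. Therefore
\begin{align*}
E(\Theta)-E(\Pi)&=\int_{-1}^1S''(a)\big[\min_x(\Pi-ax)-\min_x(\Theta-ax)\big]da\\
&=\int_{-1}^1S''(a)\big(L_a(q-p)-|\gamma|\big)^+da\le CW(\gamma).
\end{align*}
Inserting the weight $\zeta$ causes an error of at most $Cs^2\operatorname{Lip}\zeta$ per piece. There are at most $5MD/s$ pieces, and their total cost is at most $Z_Q+Ms+C(MD/s)\log D$. This proves (a).

(b) The replacements only decrease $\bar h$, so $\partial_t\bar h\le(1-u_Q^2)/2$ as distributions. For $f=\bar h-L_a$ this reads $\partial_tf+a\partial_xf\le-(u_Q-a)^2/2$. Integrate over the square and use the Cauchy--Schwarz inequality.
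\end{proof}

\subsection{Summing over scales}
\begin{proof}[Proof of Proposition \ref{bal}]
There are at most $(3AN)^{T/N}$ skeletons. So it suffices to treat a fixed one, with an exponent $c$ that does not depend on $N$. It is also enough to obtain $C\eps$ in place of $\eps$.

\emph{Step 1: flat blocks.} Apply Lemma \ref{flat} with $r=2N/\theta$ and $\delta=\theta^3/C$. The exceptional events have probability $e^{-c(\theta)N}$, and their range of dependence in $j$ depends only on $\theta$. Hence more than $\theta T/2N$ of them occur with probability at most $e^{-c'(\theta)T}$. Time reversal gives the same bound for flatness from below. A block whose square is flat from both sides is $\theta$-flat. This proves the first assertion.

\emph{Step 2: Whitney squares.} Tile the plane by the maximal dyadic squares of side $D\ge N$ that either have $D=N$ or lie at distance at least $1000D$ from the graph of $Y$. Keep those that meet $[-5AT,5AT]^2$. On $200Q$, the distance to the graph plus $N$ is comparable to $D$. Thus there are at most $CT/D$ squares of side $D$, and each $200Q$ meets boundedly many $200Q'$, all of comparable size. Choose a partition of unity $\psi_Q$, supported in $2Q$, with $\operatorname{Lip}\psi_Q\le C/D$.

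The variables $Z_Q$ split into a bounded number of independent families. By Lemma \ref{forest}(a) and H\"older's inequality, $\sum_QZ_Q\le\eps T$ outside probability $2^{CT/N}e^{-c\eps T}$.

Tile $3Q$ by equal square \emph{cells} of side about $D^{0.993}$, and put $\delta=D^{-0.001}$. Call $Q$ \emph{regular} if
\begin{itemize}
\item $d\le g+D^{0.9}$ on $30Q$;
\item all but a fraction $\delta$ of the cells are $\delta$-flat from above;
\item the same holds from below.
\end{itemize}
The first condition fails with probability at most $e^{-cD^{1.6}}$. For the second, the exceptional events of Lemma \ref{flat} split into $C\delta^{-2}$ independent families. There are of order $D^{0.014}$ cells, so a failure forces $c\delta^3D^{0.014}$ exceptional events in one family. This has probability at most $\exp(-c\delta^5D^{1.007})=\exp(-cD^{1.002})$. Both events depend only on the rings in $200Q$.

Put $\iota=0.0005$. By bounded dependence, the probability that at least $TD^{-1-\iota}$ squares of side $D$ violate one of the first two conditions is at most $2^{CT/D}e^{-cTD^{\iota}}\le e^{-T}$. The third condition is handled by time reversal. We may therefore assume that, for every $D$, at most $2TD^{-1-\iota}$ squares of side $D$ are irregular.

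\emph{Step 3: gluing.} Put $U=u_Q$ on each regular $Q$, and $U=u$ elsewhere. Suppose that all squares $Q'$ meeting $2Q$, including $Q$, are regular. Consider a cell of $Q$ that is flat from both sides and meets such a $Q'$. Since $D^{0.99}\ll\delta D^{0.993}$, Lemma \ref{loc}(b) applies on this cell to both $u_Q$ and $u_{Q'}$, with the same $a$. It follows that
\[
\iint_{2Q}|U-u_Q|\le CD^{2-\iota}.
\]

Now let $\zeta$ take values in $[0,1]$, have support in $\mathcal R=[0,T]\times[-4AT,4AT]$, and be $C_\eps/D$-Lipschitz on each $2Q$. Apply Lemma \ref{loc}(a) to $\zeta\psi_Q$. For a square that is irregular or has an irregular neighbour, use the trivial bound $C_\eps D$ instead. Summing over $Q$ gives
\begin{equation}\label{glob}
\iint S(U)\partial_t\zeta+J(U)\partial_x\zeta\ge-C\sum_QZ_Q-C_\eps\sum_{D\ge N\text{ dyadic}}TD^{-\iota}\ge-C\eps T.
\end{equation}

\emph{Step 4: the two sides of the skeleton.} Let $\varrho^+(y)=\min(y^+,1)$ and $\varrho^-=1-\varrho^+$. Let $\chi$ be a $C/(\eps T)$-Lipschitz cutoff, supported in $\mathcal R$ and equal to $1$ on $[\eps T,(1-\eps)T]\times[-3AT,3AT]$. We use \eqref{glob} with
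\[
\zeta^\pm(t,x)=\chi(t,x)\,\varrho^\pm\big((x-Y(t))/N\big).
\]

Since $S(u)=J(u)=0$, the terms containing $\nabla\chi$ are bounded by $C(\eps T)^{-1}\iint_{\mathcal R}|U-u|$. Squares of side less than $\eps^2T$ cover an area at most $C\eps^2T^2$. The larger squares are all regular when $T$ is large. On them, \eqref{macro} with $\eps^6$ and Lemma \ref{loc}(b) bound the mean of $|U-u|$ by $C\eps^2$. So these terms are $O(\eps T)$.

The remaining term is
\[
\mp\frac1N\int_0^T\!\!\int_{Y(t)}^{Y(t)+N}\chi\,\big(Y'S(U)-J(U)\big)\,dx\,dt.
\]
This strip meets only squares of side $N$. Over a $\theta$-flat block whose squares are regular, Lemma \ref{loc}(b) bounds the mean of $|U-u_j|$ by $C\sqrt\theta$. The term therefore equals
\[
\mp N\sum_j\big(w_jS(u_j)-J(u_j)\big)+O\big((\eps+\sqrt\theta+N^{-\iota})T\big).
\]
The two choices of sign give the result.
\end{proof}

\subsection{The exponential bounds}
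\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
Let $F$ be closed, and suppose that $\PP_u(X_T/T\in F)=e^{-o(T)}$ along a sequence of times. Fix $\eps$ and finitely many functions $S$. Take $\theta$ small and $N$ large. By \eqref{clock}, rounding $T$ to a multiple of $N$ is harmless.

Define a skeleton by letting $Y((j+1)N)$ be the integer closest to $X_{(j+1)N}$ within distance $AN$ of $Y(jN)$. The gaps $\Delta_j=|X_{jN}-Y(jN)|$ satisfy $\Delta_{j+1}\le(\Delta_j+P_j-AN)^+$. So outside the event in \eqref{clock}, all gaps are at most $\eps T$, and at most $\eps T/N$ of them are nonzero.

If $\Delta_j=0$ and block $j$ is $\theta$-flat, the configuration at time $jN$ is $(u_j,\theta N)$-flat within distance $KN$ of the walk. This last property is known at time $jN$. By Lemma \ref{block} and the Markov property, outside an exponentially unlikely event, at most $\eps T/N$ blocks with this property have speed outside $V_\eps(u_j)$.

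All the excluded events, including that of Proposition \ref{bal}, are exponentially unlikely. Hence some realization with $X_T/T\in F$ avoids them. Consider its empirical measure $(N/T)\sum_j\delta_{(u_j,w_j)}$. Let $\eps\to0$, let the functions $S$ exhaust a countable dense family, and extract a weak limit. We obtain a probability measure $\mu(da,dw)$, carried by the closed set $\{w\in V(a)\}$, such that $\int w\,d\mu\in F$ and
\[
\int\mu(da,dw)\int_u^aS'(b)(w-b)\,db=0.
\]
By linearity, $S'$ can be any $C^1$ function. Fubini's theorem and one-sided continuity in $b$ now give
\begin{equation}\label{AY}
\int_{\{a<b\}}(w-b)\,d\mu=0\quad(b\le u),\qquad\int_{\{a>b\}}(w-b)\,d\mu=0\quad(b\ge u).
\end{equation}
These are barycentre conditions of the kind found in the Az\'ema--Yor embedding.

Taking $b=u$ in \eqref{AY} yields
\[
\int w\,d\mu=u\,\mu(a\ne u)+v(u)\,\mu(a=u)\in[u,v(u)].
\]
This proves (i).

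For (ii) we may assume that $v(u)>u$. Choose $b>u$ so close to $u$ that $w>u$ holds $\mu$-a.e.\ on $\{u<a\le b\}$. By \eqref{AY},
\[
0=\int_{\{u<a\le b\}}(w-u)\,d\mu+(b-u)\mu(a>b),
\]
so $\mu(a>u)=0$. Suppose that $\mu(a<u)>0$, and let $a_*$ be the essential infimum of $a$. For $b\in(a_*,u)$, the conditional mean of $w$ given $a<b$ equals $b$. Letting $b\downarrow a_*$ shows that $a_*\in V(a_*)$, which is excluded. Hence $\mu(a=u)=1$ and $v(u)\in F$.

Finally, for type R and $a<u$, every point of $V(a)$ is at least $v(u)\ge u>a$. So there is no resonance in $[-1,u)$.
\end{proof}

\section{The lower bound}\label{s8}

\subsection{The cascade}
Fix $b\in(-1,u)$ and set
\[
n=\Big\lfloor\frac{\log T}{100}\Big\rfloor,\qquad\delta=\frac{u-b}{n+1},\qquad a_k=u-k\delta,\qquad\tau=\lceil\delta^{-3}\rceil.
\]
Let $N\sim T^{0.7}$ be a multiple of $\tau$, and $\sigma_n\sim T^{0.8}$ a multiple of $N$. Put $\sigma_k=100^{n-k}\sigma_n$ for $1\le k\le n+1$. Then $\sigma_1\le T^{0.9}$.

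We draw a tree of space-time segments. Level $0$ is the half-line $x_0+ut$, $t\ge0$, where $x_0=20\Lambda\sigma_1$. For $1\le k\le n$, each interval $[j\sigma_k,(j+1)\sigma_k]\subset[5\sigma_1,\infty)$ labels one segment of level $k$. This segment has velocity $a_k$, branches off its parent at time $(j-1)\sigma_k$, and ends at time $(j+1)\sigma_k$. Its parent is the segment of level $k-1$ whose label contains its own, or level $0$ if $k=1$. At most $2n+1$ segments cover any interval $[i\tau,(i+1)\tau]$.

Define $H$ on the tree by setting $H(0,x_0)=ux_0$ and letting it grow at rate $(1+a_k^2-\delta^2)/2$ along level $k$. Thus each segment has excess $\delta^2/2$.

The \emph{trap} of a segment $y(\cdot)$ of level $n$ is the set of points $(t,x)$ with $t$ in its label and
\[
y(t)-2\delta\sigma_{n+1}\le x\le y(t).
\]
Each such point is reached from the segment by a line of velocity $b=a_{n+1}$ and duration at most $2\sigma_{n+1}$. We call this line level $n+1$, and extend $H$ along it at rate $(1+b^2)/2$.

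\begin{lemma}\label{geo}
(a) $H-L_b$ is constant on each trap.

(b) If $p$ is in a trap, then $H(p)\le L_u(p)$. Moreover $H(p)\le H(q)+g(p-q)$ for every point $q$ of the tree not later than $p$.

(c) During the label of $y(\cdot)$, every other segment is at distance at least $\delta\sigma_n/2$ from it. The next segment of level $n$ lies to its right.
\end{lemma}
\begin{proof}
Put $U_i=\delta^{-2}(H-L_{a_i})$. It grows at rate $((k-i)^2-1)/2$ along level $k\le n$, and at rate $(n+1-i)^2/2$ along level $n+1$. In particular $U_{n+1}$ is constant on levels $n$ and $n+1$, which gives (a).

Let $p$ have time $t\ge5\sigma_1$, and let $t_k$ be the time at which the route from $(0,x_0)$ to $p$ enters level $k$. Then $\sigma_k\le t-t_k\le2\sigma_k$ for $1\le k\le n$, and $t-t_{n+1}\le2\sigma_{n+1}$. Hence
\[
U_0(p)\le-\tfrac12(t-2\sigma_1)+\sum_{k\ge1}k^2\sigma_k<0.
\]
This is the first inequality in (b). Since $L_{a_i}\le g$, the second follows if we find an index $i$ with $U_i(p)\le U_i(q)$.

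If $q$ is on the segment of the trap, use $U_{n+1}$. Otherwise the last segment common to the two routes has level $i-1$ for some $i\le n$. The route to $q$ leaves it at a time $t_i'$ with $|t_i'-t_i|\ge\sigma_i$, where $t_i'=\infty$ if $q$ lies on it.

Suppose that $t_i'>t_i$. The function $U_i$ is constant on the common segment, and afterwards it decreases only on level $i$. The route to $q$ spends at most $t-t_i-\sigma_i$ on that level. The route to $p$ spends at least $t-t_i-2\sigma_{i+1}$ there. So
\[
U_i(p)-U_i(q)\le-\frac{\sigma_i}2+\sigma_{i+1}+\sum_{k>i}(k-i)^2\sigma_k<0.
\]

Suppose that $t_i'<t_i$. The function $U_{i-1}$ decreases at rate $1/2$ on the common segment, is constant on level $i$, and increases on deeper levels. So
\[
U_{i-1}(p)-U_{i-1}(q)\le-\frac{\sigma_i}2+\sum_{k>i}(k-i+1)^2\sigma_k<0.
\]

For (c), the position of a segment at time $t$ is $x_0+ut-\delta\sum_k(t-t_k)$, where the sum runs over the levels $k\ge1$ of its route. Compare another segment with $y(\cdot)$. The terms of index $i$ differ by at least $\sigma_i$, and the later terms contribute at most $2\sum_{k>i}\sigma_k<\sigma_i/2$. The other segment lies to the right when $t_i'>t_i$. This is the case for the next segment of level $n$.
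\end{proof}

\subsection{The perturbed system}
A \emph{node} is a point of the tree at a time in $\tau\Z$, rounded to the lattice. It keeps its value of $H$. For consecutive nodes $p,p'$ of a segment, consider the decreasing event
\[
\mathcal G(p,p')=\{d(p,p')\le H(p')-H(p)\}.
\]
Since $\delta^2\tau/2+1\le\tau^{1/3}$, Lemma \ref{tails}(c) shows that it has probability at least $c_1$. It depends only on the rings in a \emph{box} of duration $\tau$, within spatial distance $\tau$ of $p$.

We define a law $\mathbb Q$ by feedback. The initial configuration and the rule of the walk are unchanged. Given the past at time $i\tau<T$, condition the rings in $(i\tau,(i+1)\tau]$ on all those events $\mathcal G(p,p')$, with $p$ at time $i\tau$, for which $h(p)>H(p)$. By Harris' inequality their intersection has probability at least $c_1^{2n+1}$. Therefore
\begin{equation}\label{dens}
\frac{d\mathbb Q}{d\PP_u}\le c_1^{-(2n+1)\lceil T/\tau\rceil}\le e^{CT/\log^2T}.
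\end{equation}

\begin{lemma}\label{track}
With $\mathbb Q$-probability tending to one, $|h-H|\le CT^{0.6}$ on all traps up to time $T$.
\end{lemma}
\begin{proof}
By Harris' inequality and Strassen's theorem, applied at each step, we can realize the rings as a subset of an unconditioned Poisson family that agrees with them outside the conditioned boxes. Let $d'\ge d$ be the distance of that family. With probability tending to one, the following hold in $[0,T]\times[-3T,3T]$: $|d'-g|\le T^{0.6}$; no clock rings more than $T^{0.5}$ times in a time $\tau$; and $|h(0,x)-ux|\le T^{0.6}$.

\emph{Upper bound.} Let $p,p'$ be consecutive nodes. If $h(p)>H(p)$, the conditioning gives $(h-H)(p')\le(h-H)(p)$. Otherwise $(h-H)(p')\le CT^{0.5}$. By induction along the tree, $h\le H+CT^{0.6}$ at all nodes. This extends to the traps along the lines of level $n+1$, because $d\le g+T^{0.6}$.

\emph{Lower bound.} Take a geodesic from time $0$ to a point $p$ of a trap. If it meets no conditioned box, its length is at least the $d'$-distance between its endpoints. Then $h(p)\ge L_u(p)-CT^{0.6}$.

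Otherwise let $z$ be its last point in a conditioned box, and $q$ the starting node of that box. Since $h$ is nondecreasing in time and the box was conditioned,
\[
h(z)\ge h(q)-\tau>H(q)-\tau.
\]
After $z$ the geodesic has length at least $d'(z,p)\ge g(p-q)-CT^{0.6}$. In both cases Lemma \ref{geo}(b) gives $h(p)\ge H(p)-CT^{0.6}$.
\end{proof}

\subsection{The lower bounds}
\begin{proof}[Proof of the lower bound in Theorem \ref{env}]
Take $b\in(-1,u-\eps)$. On the event of Lemma \ref{track}, at each time in $[5\sigma_1,T]$ the mean slope across the trap is $b+o(1)$. So the trap contains an interval of length $\ell$ with mean slope less than $u-\eps$. Thus $\mathbb Q(\mathcal A_T(\eps))\to1$, and \eqref{dens} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
The upper bound is Theorem \ref{lln}. The hypothesis forces type L. Decreasing $b$ slightly, we may assume that $v(b+)<b$. Build the cascade with this $b$.

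Let $z(t)$ be the rounded midpoint of the current trap. It moves at speed $b+\delta$, and by Lemma \ref{geo}(c) it jumps to the right when the trap changes. Such changes occur only at multiples of $N$. The traps are much wider than $N$, so the rectangle
\[
[jN,(j+1)N]\times[z(jN)-KN,z(jN)+KN]
\]
lies in a trap and meets no box. Given the past, its rings are therefore unconditioned. On the event of Lemma \ref{track}, the configuration on its base is $(b,CT^{0.6})$-flat.

Given such a configuration, Lemma \ref{block} and finite speed show that a walk started at $(jN,z(jN))$ has displacement at most $bN$ during the block, except with probability $2e^{-N^\nu}$. By monotonicity, the inequality $X_{jN}\le z(jN)$ then passes to the next block. It holds at time $5\sigma_1$ with probability tending to one, by the choice of $x_0$. Since $z(t)\le x_0+ut$, a union bound and \eqref{dens} give
\begin{equation}\label{held}
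\PP_u(X_T\le uT+T^{0.95})\ge e^{-CT/\log^2T}.
\end{equation}

Write $w=\lambda u+(1-\lambda)v(u)$ with $\lambda\in(0,1]$, and apply \eqref{held} at time $\lambda T$. Fix a small $\eps'>0$. By part (i) and \eqref{macro}, we lose only an exponentially small probability by also requiring that $X_{\lambda T}\ge(u-\eps')\lambda T$, and that $\eta_{\lambda T}$ is $(u,\eps'T)$-flat within distance $KT$ of the walk. If $\lambda=1$ we are done. Otherwise Lemma \ref{block}, applied to a single block of length $(1-\lambda)T$, shows that $|X_T/T-w|<\eps$ with conditional probability tending to one.
\end{proof}

\section{The example}\label{s9}
\begin{proof}[Proof of Corollary \ref{ex}]
By assumption $v(-1)<-1$ and $v(1)>1$. It suffices to prove that $v$ is continuous at $\pm1$. By particle--hole symmetry we consider only $-1$.

Suppose first that there are at most $100$ holes on $\Z$. Let $X'$ be an independent homogeneous walk with the rates of the full configuration. Say that a walk is \emph{near a hole} when a hole lies in the support of its rates. Holes move left at rate at most one, and $X'$ has drift less than $-1$. So the total time that $X'$ spends near holes, and the number of its jumps during that time, have means bounded uniformly in the initial state.

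The rates are positive, so the density of the law of $X$ with respect to that of $X'$ is bounded below when these two quantities are bounded. Thus, from any state, $X$ spends time at most $C$ near holes with probability at least $c$. By the strong Markov property this time has bounded mean. Hence $|\EE X_n-v(-1)n|\le C$ for all $n$. By finite speed, the same bound holds whenever $[-Kn,Kn]$ contains at most $100$ holes.

Now put $\kappa=N^{-0.1}$ and $n=\lfloor N^{0.05}\rfloor$. Under $\PP_{-1+3\kappa}$, the probability that some interval of length $2Kn$ in $[-N^2,N^2]$ contains more than $100$ holes, at some time $jn\le N$, is at most $CN^3(Cn\kappa)^{100}$. This tends to zero. Summing over blocks of length $n$, we get $m_N(-1+3\kappa)\to v(-1)$. By \eqref{iter},
\[
v(-1+\kappa)\le m_N(-1+3\kappa)+4\kappa\longrightarrow v(-1).
\]
Since $v$ is nondecreasing, it is continuous at $-1$.
\end{proof}

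\end{document}
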